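\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathcal E}\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1. #2}}
\newtheorem{thm}{Theorem}\newtheorem{lem}[thm]{Lemma}

\title{Weak pinning at and above the critical dimension:\\ a stationary-flow perspective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An elastic interface in a random medium stays pinned until the driving force exceeds a threshold $F_c$. We find the exponential rate of $F_c$ for the quenched Edwards--Wilkinson equation on $\Z^d$, $d\ge4$, with a smooth centered Gaussian force of small size $\eps$. We prove that $\eps^2\log F_c$ converges, and that the limit is given by the best constant in the lattice Sobolev inequality for $\ell^4$. In the critical dimension $d=4$ this confirms the exponential form predicted by collective pinning theory and disproves the predicted constant. The main tool is a measure-preserving flow on environments, along which the interface is a Gaussian linear response plus a remainder.
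\end{abstract}

\noindent{\small\textbf{Keywords:} depinning, quenched noise, critical dimension, Sobolev inequality, log-concave measures.\\
\textbf{MSC:} 60K37, 35R60, 82D30.}

\tableofcontents

\section{Introduction}

Domain walls in ferromagnets, dislocations and vortex lines are elastic objects in a frozen random environment. A small applied force deforms them without setting them in motion. The standard model for this effect is the quenched Edwards--Wilkinson equation
\begin{equation}\label{qew}
\partial_tu_x=\Delta u_x+\eps f_x(u_x)+F,\qquad x\in\Z^d ,
\end{equation}
where the random force $f$ has mean zero. The basic question is how the critical force $F_c$ depends on $\eps\ll1$. The collective pinning theory of Larkin and Ovchinnikov \cite{LO,Bl} predicts a power law for $d<4$ and an exponentially small threshold for $d=4$. For $d>4$ it gives no pinning mechanism.

Pinning by obstacles of one sign was proved in \cite{DDS}, and by forces of mean zero in \cite{DJS} for $d=1$. Motion under a large force, and criteria for it, are studied in \cite{BT,DS} and, for geometric motions, in \cite{FI}. Fyodorov, Le Doussal, Rosso and Texier \cite{FLRT} bound $F_c$ from above by counting equilibria. Their bound is explicit for $d=1$, and for $d\ge2$ it is expressed through a random determinant. To our knowledge, the literature contains no rigorous asymptotic formula for $F_c$ in any dimension $d\ge4$. We prove one in all these dimensions.

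There are two difficulties. First, the threshold is invisible to perturbation theory. To all orders in $\eps$, an equilibrium has the law of the Gaussian linear response \cite{PS}, which is not pinned. Second, the interface has to be followed up to the exponentially large length $F_c^{-1/2}$. For $d=4$, the product of the noise $f'(u)$ with the response of the interface is borderline singular, and it contributes at order one on that length.

Our approach resembles in outline the strategy that Ignat and Otto \cite{IO} used for the magnetization ripple, another elliptic problem with quenched noise. They split the solution into the Gaussian linear response and a remainder. They treat the one singular product off-line by stochastic arguments, and everything else pathwise. Our upper bound on $F_c$ has two analogous parts.
\begin{enumerate}
\item[1)] Off-line, we study $-\Delta-V$ for a Gaussian potential $V$ reweighted by the determinant of this operator. The weight is the Kac--Rice weight of \cite{FLRT}. It supplies the renormalization of the singular product.
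\item[2)] We then construct a flow on environments that preserves this law. It yields a continuous rising family of subsolutions, to which the comparison principle applies pathwise.
\end{enumerate}
The lower bound on $F_c$ comes from the energy dissipated at rare local instabilities.

\section{Heuristics for the threshold}\label{heur}

Nothing in this section is used in the proofs. Let $\gamma$ be the variance of $\eps f_x'(s)$. The mean random force on a flat piece of size $R$ is of order $\eps R^{-d/2}$, while a displacement of order one costs an elastic force $R^{-2}$. The length $\ell$ at which the two balance gives the estimate $F_c\approx\ell^{-2}$. For $d=4$ the balance is decided by the one-loop flow $dg/d\log R=3g^2/(8\pi^2)$ with $g(1)=\gamma$ \cite{Fi,NSTL}. This leads to
\begin{equation}\label{larkin}
\ell=e^{8\pi^2/(3\gamma)},\qquad \gamma\log F_c\approx-\frac{16\pi^2}{3}.
\end{equation}

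There is a competing mechanism, in the spirit of Labusch's criterion \cite{La}. The interface jumps when $V=\eps f'(u)$ makes $-\Delta-V$ unstable. A given $V$ has probability about $\exp(-\|V\|_2^2/2\gamma)$. By H\"older's inequality, the infimum of $\|V\|_2$ over unstable $V$ is
\[
S_d:=\inf_{\phi}\frac{\langle\phi,-\Delta\phi\rangle}{\|\phi\|_4^2},
\]
where $\phi\neq0$ ranges over finitely supported functions on $\Z^d$. Each jump dissipates an energy of order one, which suggests $\gamma\log F_c\approx-S_d^2/2$. We show that this mechanism determines the threshold.

\section{Main results}

Let $(f_x)_{x\in\Z^d}$ be independent copies of a centered stationary Gaussian process on $\R$. We assume that its covariance $\Gamma\not\equiv0$ is smooth and supported in $[-a,a]$. Set
\[
\sigma^2:=-\Gamma''(0),\qquad\gamma:=\sigma^2\eps^2,\qquad\Delta u_x:=\sum_{y\sim x}(u_y-u_x).
\]
We call $u$ an \emph{$F$-supersolution} on a set if $\Delta u+\eps f(u)+F\le0$ there. As in \cite{DDS,DJS}, pinning means that a nonnegative supersolution exists on all of $\Z^d$. Such a function is a barrier for \eqref{qew} with flat initial data. Let $F_c$ be the supremum of the forces for which this happens almost surely.

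\begin{thm}\label{T}
For every $d\ge4$,
\[
\lim_{\eps\downarrow0}\ \eps^2\log F_c=-\frac{S_d^2}{2\sigma^2}.
\]
More precisely, let $\eta>0$ and let $\eps$ be small enough. If $F\le e^{-(S_d^2/2+\eta)/\gamma}$, then almost surely there is a nonnegative $F$-supersolution on $\Z^d$. If $F\ge e^{-(S_d^2/2-\eta)/\gamma}$, then almost surely no $F$-supersolution on $\Z^d$ is bounded from below.
\end{thm}

Since $S_4\le7$ (see the Appendix), we have $S_4^2/2<8\pi^2/3$. So for $d=4$ the threshold exceeds even $\ell^{-1}$, and \eqref{larkin} fails for this model. The theorem uses the lattice and the Gaussian tails, and we make no claim for other disorder.

The first lemma reduces the theorem to one box. Let $B_R(x)$ be the cube of radius $R$ around $x$, let $B_R=B_R(0)$, and let $\bar B_R$ be $B_R$ together with its neighbors. Let $q(R,F)$ be the probability that some $u\ge0$ on $\bar B_R$ with $u_0<1$ is an $F$-supersolution on $B_R$.

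\begin{lem}\label{Lbox}
There are $c,C>0$ depending only on $d$ and $\Gamma$ such that the following holds for $R\ge C$, $F\ge0$ and $\eps\le1$.

i) Let $h\ge a$. Suppose that with probability at least $1-c$ some $u:\bar B_R\to[0,h]$ is an $F$-supersolution on $B_R$. Then almost surely there is a nonnegative $(F-Ch/R^2)$-supersolution on $\Z^d$.

ii) If $q(R,F)\le R^{-A}$ with $A=10d+15$, then almost surely no $(F+2R^{-2})$-supersolution on $\Z^d$ is bounded from below.
\end{lem}

To check ii) we work on the torus $\Lambda=(\Z/N\Z)^d$. For $V\in\R^\Lambda$ put
\[
L:=-\Delta+N^{-2},\qquad H:=L-V,\qquad G:=H^{-1},\qquad\psi:=N^{-2}G\mathbf 1 .
\]
If $H$ is positive definite, then $G$ has positive entries. If $V=\eps f'(u)$ at an equilibrium $u$, then $\psi$ is the velocity of $u$ when the force increases at rate $N^{-2}$. We call $\chi:\R^\Lambda\to[0,\infty)$ a \emph{cutoff} if it is bounded, Lipschitz, nonincreasing in each variable and not identically zero, and if $H$ is uniformly positive definite on its support. It defines the probability measure
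\[
d\nu_\chi\ \propto\ \chi(V)\det H\ e^{-\|V\|_2^2/2\gamma}\,dV .
\]
The next lemma turns this static measure into a moving interface.

\begin{lem}\label{Lflow}
Let $\chi$ be a cutoff and $B>0$. There are smooth random functions $(\omega_x)_{x\in\Lambda}$ and a process $(V^b)_{0\le b\le B}$ with the following properties.

i) The law of $\omega$ is that of $f$, reweighted by $\chi\det H$ evaluated at $V=\eps\omega'(0)$. Each $V^b$ has law $\nu_\chi$.

ii) With $v:=\eps L^{-1}\omega(0)$ and $U(b):=\int_0^b\psi(V^{b'})\,db'$, almost surely
\begin{equation}\label{sub}
L\big(v+U(b)\big)\le N^{-2}b+\eps\,\omega(U(b))\qquad\text{for all }b\in[0,B].
\end{equation}
\end{lem}

Here $v$ is the Gaussian linear response and $U(b)$ is the remainder. The family is useful only if it rises. This is the content of the off-line estimate.

\begin{lem}\label{Loff}
Let $\alpha<S_d^2/4$, let $\eta>0$ be small depending on $\alpha$, and let $A'>0$. For $N$ large and $\gamma\log N\le\alpha$, there is a cutoff $\chi$ such that $\psi\le N^\eta$ on its support and $\nu_\chi(\min\psi\le N^{-\eta})\le N^{-A'}$.
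\end{lem}

The last lemma provides the hypothesis of Lemma \ref{Lbox} i).

\begin{lem}\label{Ltrap}
For every $\eta>0$ one can choose $R,h,F$ depending on $\eps$ such that, as $\eps\downarrow0$,
\[
R,h\to\infty,\qquad h/R^2=o(F),\qquad F\ge e^{-(S_d+\eta)^2/2\gamma},
\]
and with probability tending to one some $u:\bar B_R\to[0,h]$ is an $F$-supersolution on $B_R$.
\end{lem}

\textit{Outline of the paper.} Lemma \ref{Lbox} is proved in Section \ref{sbox} and Theorem \ref{T} in Section \ref{smain}. Section \ref{ssto} contains the proofs of Lemmas \ref{Lflow}, \ref{Loff} and \ref{Ltrap}. Standard facts are listed in the Appendix.

\section{From one box to the lattice. Proof of Lemma \ref{Lbox}}\label{sbox}

We use \emph{shear invariance}: for every deterministic $w$, the field $f_x(w_x+\cdot)$ has the law of $f$. Replacing $u$ by $u-w$ therefore only changes the force from $F$ to $F+\Delta w$. Part i) follows the percolation method of \cite{DDS}. Part ii) is a multiscale criterion in the spirit of \cite{BT}.

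\begin{proof}[Proof of i)]
For $(i,j)\in\Z^d\times\Z$ let
\[
x_i=\lfloor R/(4\sqrt d)\rfloor\, i,\qquad w_{ij}(x)=hj+C_1h|x-x_i|^2/R^2,\qquad F'=F-2dC_1h/R^2 .
\]
Call $(i,j)$ open if there is an $F'$-supersolution on $B_R(x_i)$ that lies between $w_{ij}$ and $w_{ij}+h$ on $\bar B_R(x_i)$. This has probability at least $1-c$. Since $h\ge a$, the range of dependence is bounded in terms of $d$ and $C_1$. For small $c$, the open sites dominate a Bernoulli percolation of density close to one \cite{LSS}. By \cite[Theorem 1]{DDGHS}, there is almost surely a $1$-Lipschitz function $j(i)\ge1$ such that every $(i,j(i))$ is open.

Let $u$ be the pointwise minimum of the corresponding supersolutions $u^i$. Suppose $x\in\bar B_R(x_i)\setminus B_R(x_i)$, and choose $i'$ with $|x-x_{i'}|\le R/8$. Then $|j(i)-j(i')|\le C_d$, so $u^i_x>u_x^{i'}$ if $C_1=C_1(d)$ is large. Hence the minimum at $x$ is attained by an $i$ with $x\in B_R(x_i)$, and $\Delta u_x\le\Delta u^i_x$. Thus $u\ge0$ is an $F'$-supersolution.
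\end{proof}

\begin{proof}[Proof of ii)]
Let $R'=R^5$ and $F'=F+R^{-2}$. We claim that
\begin{equation}\label{rec}
q(R',F')\le\big(CR^{5d+7}q(R,F)\big)^{10}+e^{-R}.
\end{equation}
Outside an event of probability $e^{-R}$, we have $|\eps f_x(s)|\le R/2$ for $x\in B_{R'}$ and $|s|\le R^9$. We work outside this event.

Let $T\ge0$ be the even function on $\Z$ with $T(0)=0$ and second difference $R\,1_{[-2R,2R]}$. For a list $y^1,\dots,y^n\in B_{R'}$ with $0\le n\le9$, and an integer $j\in[-CR^7,0]$, set
\[
w^j(x)=j-\frac{|x|^2}{2dR^2}+\sum_{l\le n}T(x_1-y_1^l).
\]
On $\bar B_{R'}$ the sum is $O(R^7)$. So $w^j\le0$ there for the lowest $j$, and $w^j+1\le0$ on $\bar B_{R'}\setminus B_{R'-R}$ for all $j$.

Say that $(x,j)$ \emph{fails} if some $F'$-supersolution on $B_R(x)$ satisfies $u\ge w^j$ on $\bar B_R(x)$ and $u_x<w^j_x+1$. Since $\Delta w^j\ge-R^{-2}$, this has probability at most $q(R,F)$. It depends only on the noise in $B_R(x)$. It cannot happen for $x\in B_{2R}(y^l)$, because there it would force $\Delta u_x\ge R-1-2d$.

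Now let $u\ge0$ be an $F'$-supersolution on $B_{R'}$ with $u_0<1$. If no pair with $x\in B_{R'-R}$ failed, induction on $j$ would give $u\ge w^0+1$, which is false at the origin. So for every list some pair fails, and we append its site to the list. Starting from the empty list, we obtain ten failures in disjoint boxes. For a fixed sequence of pairs these are independent, and a union bound gives \eqref{rec}.

By the choice of $A$, \eqref{rec} implies $q(R',F')\le R'^{-A}$. Iterating, $q(R_k,F+2R^{-2})\to0$ along $R_k=R^{5^k}$. By stationarity, almost surely, for every integer $j$, each $(F+2R^{-2})$-supersolution $u\ge j$ satisfies $u\ge j+1$. Hence none is bounded from below.
\end{proof}

\section{Proof of the main result: Theorem \ref{T}}\label{smain}

Lemma \ref{Ltrap} and Lemma \ref{Lbox} i) give the assertion for small forces. For the other assertion fix $\alpha<S_d^2/4$ and a small $\eta>0$, and set
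\[
N=\lfloor e^{\alpha/\gamma}\rfloor,\qquad B=N^{2\eta},\qquad R=\lfloor N/3\rfloor,\qquad F=N^{-2+4\eta}.
\]
Apply Lemma \ref{Lflow} with the cutoff of Lemma \ref{Loff}.

Since $\Gamma'(0)=0$, the vectors $\omega(0)$ and $\omega'(0)$ are independent before reweighting. So $v$ is still Gaussian, and $\E v_x^2\le C\eps^2\log N\le C$ by (A1). By Markov's inequality, $\min\psi(V^b)>N^{-\eta}$ for at least half of the $b\in[0,B]$, except with probability $2N^{-A'}$. Thus, except with probability $N^{-A-1}$,
\begin{equation}\label{good}
\max|v|\le\log N,\qquad \tfrac12N^\eta\le U(B)\le N^{3\eta}.
\end{equation}

Put $\kappa=a+\log N$, $z(b)=v+U(b)-\kappa$ and $\tilde f_x(s)=\omega_x(s+\kappa-v_x)$. The restriction of $\omega$ to $[a,\infty)$ is independent of $(\omega(0),\omega'(0))$ and is not affected by the reweighting. So, conditionally on $\max|v|\le\log N$, the field $\tilde f$ has the law of $f$ on $[0,\infty)$. On the event \eqref{good} we have $z(0)<0$, $z\le N^{3\eta}$ and $z_0(B)\ge1$. By \eqref{sub},
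\[
\Delta z+\eps\tilde f(z)+N^{-2}B\ge0\qquad\text{wherever }z\ge0 .
\]

Embed $\bar B_R$ in $\Lambda$ and let $w=-2N^{3\eta}|x|^2/R^2$. By shear invariance we may realize $f_x(s)=\tilde f_x(s-w_x)$ for $s\ge0$. Let $u\ge0$ be an $F$-supersolution on $B_R$. The continuous family $z(b)+w$ starts below $u$ and stays negative on $\bar B_R\setminus B_R$. At a first point of contact we would have $z\ge0$ and
\[
\Delta u+\eps f(u)+F\ge F-N^{-2}B+\Delta w>0,
\]
which is impossible. Hence $u_0>z_0(B)\ge1$, and so $q(R,F)\le R^{-A}$. Lemma \ref{Lbox} ii) applies at the force $F+2R^{-2}$. Letting $\alpha\uparrow S_d^2/4$ and $\eta\downarrow0$ completes the proof. \qed

\section{Estimates of the stochastic terms}\label{ssto}

\subsection{The stationary flow. Proof of Lemma \ref{Lflow}}

The cutoff is compensated by a force acting on the velocity $\omega''(0)$, as in Hamiltonian Monte Carlo \cite{DKPR}. The point is that this force has a favorable sign.

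\step{1}{A continuity equation.} Let $\hat\nu$ be the law of $\omega$ described in i). Put $V=\eps\omega'(0)$ and $\mu_x=-\eps\psi_x\partial_x\chi/\chi\ge0$, where $\partial_x=\partial/\partial V_x$. Consider the vector field
\begin{equation}\label{vf}
\dot\omega_x=\psi_x\,\omega_x'-\mu_x\,\Gamma''.
\end{equation}
We use the coordinates $\omega_x^{(j)}(s)$ with $j\ge0$ and $s\in\mathbb Q$. All components of \eqref{vf} are $\hat\nu$-integrable. Let $\Phi$ be a smooth bounded function of finitely many coordinates, with bounded derivatives. Let $A_x$ generate the translations of $\omega_x$, and let $D_x$ be the derivative in $\omega_x$ in the direction $\Gamma''$.

The quantity $J_x=\psi_x\det H$ is a sum of cofactors and does not depend on $V_x$. Under the unweighted law, translation invariance gives
\[
0=\E[A_x(J_x\chi\Phi)]=\E[J_x\chi A_x\Phi]+\eps\,\E[J_x\,\partial_x\chi\,\Phi\,\omega_x''(0)].
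\]
(To justify the chain rule, mollify $\chi$ first.) The variable $\omega_x''(0)$ is independent of $V$, and its covariance with $\omega_x(s)$ is $\Gamma''(s)$. Gaussian integration by parts therefore replaces $\Phi\,\omega''_x(0)$ by $D_x\Phi$. We obtain
\[
\int\sum_x\big(\psi_xA_x\Phi-\mu_xD_x\Phi\big)\,d\hat\nu=0 .
\]

\step{2}{Integral curves.} The superposition principle in $\R^\infty$ \cite[Theorem 7.1]{AT} states the following. A solution of the continuity equation for a Borel field with integrable components is the family of time marginals of a random integral curve. So there is a solution $(\omega^b)_{b\le B}$ of \eqref{vf} such that every $\omega^b$ has law $\hat\nu$. Set $\omega=\omega^0$ and $V^b=\eps(\omega^b)'(0)$.

By Fubini, the right-hand side of \eqref{vf} is almost surely integrable in $b$ with values in $C^j([-k,k])$, for all $j$ and $k$. So \eqref{vf} is a linear transport equation for smooth functions. Integrating along characteristics and using $-\Gamma''\le\sigma^2$, we get
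\[
\omega^b_x(0)=\omega_x(U_x(b))-\int_0^b\mu_x(b')\,\Gamma''\big(U_x(b)-U_x(b')\big)\,db'
\le\omega_x(U_x(b))+\sigma^2\int_0^b\mu_x .
\]
On the other hand, \eqref{vf} at $s=0$ and $L\psi=N^{-2}+V\psi$ give
\[
\eps\omega^b(0)-\eps\omega(0)=LU(b)-N^{-2}b+\eps\sigma^2\int_0^b\mu .
\]
Combining the two displays proves \eqref{sub}. \qed

\subsection{Estimate of the off-line term. Proof of Lemma \ref{Loff}}

Let $p=2d/(d-2)\le4$, let $p'$ be its dual exponent, and put
\[
G^0=L^{-1},\qquad\EE(\phi)=\langle\phi,H\phi\rangle,\qquad\lambda(V)=\min_{\|\phi\|_p=1}\EE(\phi).
\]
The parameters are chosen in this order: $\eta$ and $\lambda_0$ small depending on $\alpha$, then $\delta$ small, then $K$ large, then $N$ large. Constants $c_d,C_d$ depend only on $d$. All estimates are uniform in $\gamma\le\alpha/\log N$. In particular $\gamma\to0$.

\step{1}{A convex domain.} For $x\in\Lambda$ and $\rho=1,2,4,\ldots\le N$, consider the functions $\phi$ supported in $B_{K\rho}(x)$ with $\|\phi\|_p=1$. If $\rho\ge2$, require also that $\|\phi\|_{\ell^p(Q)}\le\delta$ on all cubes $Q$ of radius $\rho/2$. Let $\lambda_{x,\rho}(V)$ be the minimum of $\EE$ over this class. It is concave and nonincreasing in $V$. We claim that, for $K$ large depending on $\lambda_0$ and $\delta$,
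\begin{equation}\label{cc}
\lambda_{x,\rho}\ge3\lambda_0\text{ for all }x,\rho\quad\Longrightarrow\quad\lambda\ge\lambda_0 .
\end{equation}
This is a concentration-compactness argument \cite{Li}. If \eqref{cc} fails, lower $V$ by a constant until $\lambda=\lambda_0$. A minimizer $\phi\ge0$ solves $H\phi=\lambda_0\phi^{p-1}$. Let $\rho$ be minimal such that $\|\phi\|_{\ell^p(B_\rho(x))}\ge\delta/2$ for some $x$.

Take $0\le\zeta\le1$ equal to $1$ on $B_\rho(x)$ and supported in $B_{K\rho}(x)$. We can arrange that both $\|\nabla\zeta\|_d$ and the $\ell^p$ norm of $\phi$ on $\{0<\zeta<1\}$ are $o_K(1)$. Indeed, use a logarithmic cutoff in the best of many disjoint annuli. With $m=\|\zeta\phi\|_p^p\ge(\delta/2)^p$, identity (A2) gives
\[
\lambda_0m^{2/p}\le\EE(\zeta\phi)\le\lambda_0m+o_K(1).
\]
Hence $m=1-o_K(1)$. The normalized function $\zeta\phi$ then shows that $\lambda_{x,\rho}\le2\lambda_0$, a contradiction.

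Where the hypothesis of \eqref{cc} holds, put
\[
Y_0=N^\eta-\max\psi,\qquad Y=\min\{Y_0,\ \min_{x,\rho}\lambda_{x,\rho}\},
\]
and put $Y=0$ elsewhere. Each $\psi_x$ is convex and nondecreasing in $V$, by the Feynman--Kac formula. So for $\theta\in[4\lambda_0,5\lambda_0]$ the set $\mathcal D=\{Y\ge\theta\}$ is convex and translation invariant, and it contains $0$ in its interior. The function
\[
\chi=\int_{4\lambda_0}^{5\lambda_0}1_{\{Y\ge\theta\}}\,d\theta
\]
is a cutoff, and $\nu_\chi$ is a mixture of the measures $\nu\propto1_{\mathcal D}\det H\,e^{-\|V\|_2^2/2\gamma}dV$. It suffices to prove the lemma for these, uniformly in $\theta$. From now on $\E$ refers to $\nu$.

Since $\log\det H$ is concave, (A3) applies to $\nu$. On $\mathcal D$ we have $\|G\|_{p'\to p}\le1/\lambda_0$. By the resolvent identity and $d/2\ge2$,
\begin{equation}\label{lip}
\|G(V)-G(V')\|_{p'\to p}\le\lambda_0^{-2}\|V-V'\|_2 .
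\end{equation}

\step{2}{First moments.} The cofactor $G_{zy}\det H$ does not depend on $V_z$. Replace $1_{\mathcal D}$ by $\min\{1,(Y-\theta)_+/\kappa\}$, integrate by parts, and let $\kappa\downarrow0$. This gives
\begin{equation}\label{ward}
\pi_{zy}:=-\E[V_zG_{zy}]=\gamma\lim_{\kappa\downarrow0}\kappa^{-1}\E\big[1_{\{Y<\theta+\kappa\}}|\partial_zY|\,G_{zy}\big]\ge0 .
\end{equation}
Since $LG=1+VG$, we have $\E G=G^0(1-\pi)$. The kernel $\pi$ is translation invariant, with row sum $\varpi:=1-\E\psi_0$. Hence for $g\ge0$,
\begin{equation}\label{mean}
G^0g-\varpi\|G^0g\|_\infty\le\E\,Gg\le G^0g .
\end{equation}
For fixed $N$, the number $\varpi$ is continuous in $\gamma$ and tends to $0$ with $\gamma$. \emph{We assume from now on that $\varpi\le N^{-\eta}$, and we shall deduce that $\varpi\le\frac12N^{-\eta}$.} By continuity, the assumption then holds for all $\gamma\le\alpha/\log N$.

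\step{3}{Higher moments.} Let $g\ge0$ be nonzero, let $h=Gg$, fix $x$, and let $u=G_{x\,\cdot}$. For $s>0$ define
\[
\phi_s=\Big(\frac{3}{sh_x}\Big)^{1/2}\frac{u\,sh}{u+sh}.
\]
Then $H\phi_s\ge0$, because $\phi_s$ is a minimum of nonnegative combinations of $u$ and $h$. Moreover $\EE(\phi_s)\le1$. To see this, put $\Phi(y)=sy/(s+y)$ and $\Psi(y)=\int_0^y\Phi'^2\le s/3$. By (A2) and Cauchy--Schwarz,
\[
\EE\big(h\Phi(u/h)\big)\le\big\langle Hu,\ h\Psi(u/h)\big\rangle\le sh_x/3 .
\]
Since $\int_0^\infty y(1+y)^{-4}dy=1/6$, the gradient of $\log h_x$ with respect to $V$ satisfies
\begin{equation}\label{qv}
\Theta_x:=|\nabla_V\log h_x|^2=\sum_z\frac{G_{xz}^2h_z^2}{h_x^2}=\frac23\int_0^\infty\|\phi_s\|_4^4\,\frac{ds}s .
\end{equation}
The bounds $\lambda\ge\lambda_0$, $\|u\|_4\le1/\lambda_0$ and $\|h\|_4\le\|g\|_{4/3}/\lambda_0$ give
\begin{equation}\label{three}
\|\phi_s\|_4^4\le C\min\big\{1,\ (sh_x)^{-2},\ s^2\|g\|_{4/3}^4h_x^{-2}\big\}.
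\end{equation}

Normalize $\|g\|_{4/3}=1$ and let $\Xi^2=\log(e/(\lambda_0h_x))\ge1$. Then $\Theta_x\le C\Xi^2$, so $\Xi$ is $C$-Lipschitz on $\mathcal D$. By (A3) it has Gaussian tails of variance $C\gamma$ around its median $\bar\Xi$. If $\E h_x\ge N^{-2d}$, this forces $\bar\Xi^2\le C\log N$, and so $\gamma\bar\Xi^2\le C$. Since
\[
|\Xi^2-\bar\Xi^2|\le2\bar\Xi\,|\Xi-\bar\Xi|+|\Xi-\bar\Xi|^2,
\]
we conclude that $\E h_x^q\le C_q(\E h_x)^q$ for every fixed real $q$.

We apply this to $g=\delta_z+N^{-d}\mathbf 1$ and to $g^r:=r^{-2}1_{B_r}$, $1\le r\le N$. Write $h^r=Gg^r$, so that $h^N=\psi$. By \eqref{mean} and (A1), for $q\ge1$,
\begin{equation}\label{mom}
\E G_{xz}^q\le C_q(G^0_{xz})^q,\qquad\E(h_z^r)^q\le C_q,\qquad\E(h^r_y)^{-q}\le C_q\quad(y\in B_r).
\end{equation}
In particular,
\[
M(r):=\max_{y\in B_r}\frac{\E(h^r_y)^4}{(\E h^r_y)^4}\le C .
\]
These constants depend on $\lambda_0$. Steps 4 and 5 improve the bound on $M$ to one that does not.

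\step{4}{A Sobolev inequality for typical $V$.} Let $\bar S_d$ be the sharp constant in $\bar S_d\|\phi\|_{L^p}^2\le\|\nabla\phi\|_{L^2}^2$ on $\R^d$. Put $S(r)=\bar S_d$ if $r\le N/\log N$, and $S(r)=c_d$ otherwise.

\emph{Claim. For each $\beta>0$ there is $\delta_0=\delta_0(\beta,\lambda_0,d)>0$ with the following property. For every $K_0$, and for $r\le N$ and $N$ large enough, it holds with probability at least $1-\beta$ that
\begin{equation}\label{sob}
\|\phi\|_p\le M(r)^{1/4}S(r)^{-1/2}+\beta
\end{equation}
for all $\phi$ supported in $B_r$ with $\EE(\phi)\le1$ and $\|\phi\|_{\ell^p(Q)}\le\delta_0$ on all cubes $Q$ of radius $r/K_0$.} Here ``large enough'' means $r\ge r_0$ and $N\ge N_0$, with $r_0$ independent of $N$.

We may assume $\phi\ge0$. Write $h=h^r$ and $\phi=r^{1-d/2}h\varphi$. By \eqref{mom}, with probability $1-\beta/2$ the averages of $h^{\pm q}$ over $B_r$ are bounded by a constant, for a large $q=q(d)$. By (A2) and H\"older's inequality,
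\[
\avg_{B_r}\big(|r\nabla\varphi|^{m}+\varphi^{m}\big)\le C
\]
for some $m<2$ close to $2$. By Sobolev embedding, $\avg_{B_r}\varphi^{m^*}\le C$ with $m^*>2$. Split
\[
\phi=\phi^<+\phi^>,\qquad\phi^>=r^{1-d/2}h(\varphi-k)_+ .
\]
By (A2) both parts have energy at most $1$. By H\"older's inequality, $\|\phi^>\|_2^2\le o_k(1)\,r^2$.

Take a partition of unity $\sum\zeta_i^2=1$ subordinate to cubes of radius $r/K_0$. Using $\lambda\ge\lambda_0$ and (A2),
\[
\|\phi^>\|_p^p\le C_d\,\delta_0^{p-2}\sum_i\|\zeta_i\phi^>\|_p^2\le C_d\,\delta_0^{p-2}\lambda_0^{-1}\big(1+K_0^2\,o_k(1)\big).
\]
Choose $\delta_0$ and then $k$ so that $\|\phi^>\|_p\le\beta/2$.

Next divide $B_r$ into boxes $Q$ with sides between $\kappa r$ and $2\kappa r$. Let $\bar\varphi$ and $\bar h$ be the piecewise constant functions given by the averages of $\varphi\wedge k$ and of $G^0g^r$ over these boxes. By Poincar\'e's inequality, $\avg|\varphi\wedge k-\bar\varphi|\le C\kappa$. Hence
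\[
\|\phi^<-r^{1-d/2}h\bar\varphi\|_p=o_\kappa(1).
\]
The number of boxes is fixed and $\gamma\to0$. So \eqref{lip}, \eqref{mean}, (A1) and (A3) show that, with probability tending to one, for all $Q$ and $Q'$,
\[
\avg_Qh\ge(1-C\kappa)\bar h,\qquad(\avg_Qh^p)^{1/p}\le\big(M(r)^{1/4}+C\kappa\big)\bar h,
\]
\[
\langle1_Q,G1_{Q'}\rangle\le(1+\kappa)\langle1_Q,G^01_{Q'}\rangle .
\]
Put $\bar\phi=r^{1-d/2}\bar h\bar\varphi$. The second bound gives $\|\phi^<\|_p\le(M(r)^{1/4}+o_\kappa(1))\|\bar\phi\|_p+o_\kappa(1)$. The other two give
\[
(1-C\kappa)\|\bar\phi\|_p^p-o_\kappa(1)\|\bar\phi\|_p^{p-1}
\le\langle\bar\phi^{p-1},\phi^<\rangle
\le\langle\bar\phi^{p-1},G\bar\phi^{p-1}\rangle^{1/2}
\le\frac{1+\kappa}{S(r)^{1/2}}\|\bar\phi\|_p^{p-1}.
\]
The last inequality uses (A1) and the dual Sobolev inequality for step functions, for $r$ large. Taking $\kappa$ small proves \eqref{sob}.

\step{5}{The growth of $M$.} We claim that, uniformly in $s\in[0,1]$,
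\begin{equation}\label{M}
M(N^s)\le
\begin{cases}
1+o(1),&d\ge5,\\
(1-8\alpha s/\bar S_4^2)^{-1}+o(1),&d=4.
\end{cases}
\end{equation}
Note that $8\alpha<2S_4^2\le98<32\pi^2/3=\bar S_4^2$.

Let $h=h^r$ and $x\in B_r$. We use Herbst's argument \cite{Le}. The logarithmic Sobolev inequality in (A3) gives
\[
\frac{d}{dq}\Big(\frac1q\log\E h_x^q\Big)\le\frac\gamma2\,\frac{\E[h_x^q\Theta_x]}{\E h_x^q}.
\]
Suppose that $\Theta_x\le\Theta^*+Z$ with $\Theta^*$ deterministic. Integrating over $1\le q\le4$ and using \eqref{mom},
\begin{equation}\label{herbst}
\log\frac{\E h_x^4}{(\E h_x)^4}\le6\gamma\big(\Theta^*+C\|Z\|_{L^2(\nu)}\big).
\end{equation}
If $d\ge5$, then \eqref{qv} and \eqref{mom} give $\|\Theta_x\|_{L^2(\nu)}\le C\sum_z(G^0_{xz})^2\le C$. This proves \eqref{M}.

Let $d=4$. Substitute $s=\rho^{-2}$ in \eqref{qv}, and write $\phi^\rho$ for the corresponding $\phi_s$. By \eqref{three},
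\[
\Theta_x\le\frac43\int_1^r\|\phi^\rho\|_4^4\,\frac{d\rho}\rho+Ch_x^{-2},\qquad\|\phi^\rho\|_4^4\le\lambda_0^{-2}.
\]
By \eqref{mom}, the $L^8(\nu)$ norm of $\phi^\rho(z)$ is at most $C\min\{\rho^{-1},\rho|z-x|^{-2}\}$. Cut $\phi^\rho$ off between the radii $K_1\rho/2$ and $K_1\rho$ around $x$. By (A2) and $H\phi^\rho\ge0$, this raises the energy by at most a random amount of mean $CK_1^{-2}$. It lowers $\|\phi^\rho\|_4^4$ by an amount of mean at most $CK_1^{-4}$. Moreover,
\[
\|\phi^\rho\|_{\ell^4(Q)}\le|Q|^{1/8}\|\phi^\rho\|_8,\qquad\E\|\phi^\rho\|_8^8\le C\rho^{-4}.
\]
So with high probability the local norms are below any given $\delta_0$, on all cubes whose radius is a small multiple of $\rho$. Step 4 and translation invariance now give the following. For each $\beta'>0$ there are $K_1$ and $\rho_0$ such that
\[
\nu\big(\|\phi^\rho\|_4^4>\bar S_4^{-2}M(K_1\rho)+\beta'\big)\le\beta'\qquad\text{for }\rho_0\le\rho\le N/\log^2N .
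\]
The remaining values of $\rho$ have logarithmic measure $o(\log N)$. Since $M\le C$ and $\beta'$ is arbitrary, \eqref{herbst} applies with
\[
\Theta^*=\frac4{3\bar S_4^2}\int_1^rM(\rho)\,\frac{d\rho}\rho,\qquad\|Z\|_{L^2(\nu)}=o(\log N).
\]
Thus $\log M(N^s)\le8\alpha\bar S_4^{-2}\int_0^sM(N^{s'})\,ds'+o(1)$. Comparison with the equation $y'=8\alpha\bar S_4^{-2}e^y$ proves \eqref{M}.

\step{6}{The boundary of $\mathcal D$ is rarely approached.} For $\rho=N^s$ let $Y_\rho=\min_{x\in B_\rho}\lambda_{x,\rho}$. We claim that
\begin{equation}\label{tail}
\nu(Y_\rho<2\theta)\le N^{-2(1-s)-3\eta}.
\end{equation}
By (A3), it suffices to find a set of probability at least $1/2$ whose distance $D$ from $\{Y_\rho<2\theta\}$ satisfies
\begin{equation}\label{need}
D^2\ge4\alpha(1-s)+6\alpha\eta .
\end{equation}
If $Y_\rho(V)<2\theta$, then some $\phi$ in one of the classes has $\EE_V(\phi)<2\theta$. It is supported in $B_r$, where $r=\min\{2K\rho,N\}$. For any $V'$,
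\begin{equation}\label{dist}
\|V-V'\|_2\,\|\phi\|_4^2\ge\EE_{V'}(\phi)-2\theta .
\end{equation}
Fix $\beta\le1/2$ small depending on $\alpha$, and take $\delta\le\lambda_0^{1/2}\delta_0(\beta,\lambda_0,d)$. Since $\EE_{V'}(\phi)\ge\lambda_0$, Step 4 with $K_0=4K$ applies to $\phi/\EE_{V'}(\phi)^{1/2}$ once $r\ge r_0$. We may assume $r_0>2K$. There are three cases.

\emph{Case $r<r_0$.} By \eqref{lip}, \eqref{mean} and (A1), with probability tending to one, $G_{xy}(V')\le G^\infty_{xy}+o(1)$ on $B_r$. Here $G^\infty$ is the Green function of $\Z^d$. By duality,
\[
\EE_{V'}(\phi)\ge(S_d-o(1))\|\phi\|_4^2\qquad\text{and}\qquad\EE_{V'}(\phi)\ge c_d .
\]
So $D\ge(1-C_d\lambda_0)(S_d-o(1))$. Since $S_d^2>4\alpha$, this gives \eqref{need} for small $\eta$ and $\lambda_0$.

\emph{Case $r\ge r_0$, $d\ge5$.} By \eqref{sob} and \eqref{M}, $\EE_{V'}(\phi)\ge c_d$ for typical $V'$. Also $\|\phi\|_4^4\le\delta^{4-p}$ with $p<4$. So $D\ge S_d$ for small $\delta$.

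\emph{Case $r\ge r_0$, $d=4$.} Now $\|\phi\|_4=1$. If $r\le N/\log N$, then \eqref{sob}, \eqref{M} and \eqref{dist} give
\[
D^2\ge\bar S_4^2-8\alpha s-C(\beta+\lambda_0)-o(1),
\]
with $C$ depending only on $\alpha$. This implies \eqref{need}, because
\[
\bar S_4^2-8\alpha s=8\alpha(1-s)+(\bar S_4^2-8\alpha).
\]
If $r>N/\log N$, the same bounds give $D\ge c(\alpha)>0$. Then $1-s=o(1)$, so \eqref{need} holds for small $\eta$.

This proves \eqref{tail}. In addition, \eqref{mom} shows that $\nu(Y_0<2\theta)$ is smaller than any power of $N$.

\step{7}{Conclusion.} Summing \eqref{ward} over $y$ and averaging over $z$, we get
\[
\varpi\le\gamma N^{2-d+\eta}\limsup_{\kappa\downarrow0}\kappa^{-1}\E\Big[1_{\{Y<\theta+\kappa\}}\sum_z|\partial_zY|\Big].
\]
At each $V$, the function $Y$ equals either $Y_0$ or one of $C(N/\rho)^d$ translates of some $Y_\rho$. In the first case $\sum_z|\partial_zY|\le N^C$. In the second case, almost everywhere, $\sum_z|\partial_zY|=\|\phi\|_2^2\le C\rho^2$ for a minimizer $\phi$.

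Let $Y'$ be any of these concave functions. By Pr\'ekopa's theorem, $y\mapsto\nu(Y'\ge y)$ is log-concave, and it equals $1$ at $y=\theta$. Therefore, for $\kappa\le\theta$,
\[
\nu(Y'<\theta+\kappa)\le-\frac\kappa\theta\log\nu(Y'\ge2\theta)\le C\kappa\,\nu(Y'<2\theta).
\]
With \eqref{tail}, and with $\rho$ running over the dyadic values,
\[
\varpi\le CN^{2+\eta}\sum_\rho\rho^{2-d}\,\rho^2N^{-2-3\eta}+N^{-1}\le\tfrac12N^{-\eta}.
\]
This closes the continuity argument of Step 2. Hence \eqref{mom} holds, and for $r=N$ it gives $\nu(\min\psi\le N^{-\eta})\le C_qN^{d-q\eta}$ for every $q$. \qed

\subsection{Estimate of the dissipation. Proof of Lemma \ref{Ltrap}}

\step{1}{A trap that cannot be crossed slowly.} Choose a finitely supported $\phi\ge0$ with $\langle\phi,-\Delta\phi\rangle<(S_d+\eta/2)\|\phi\|_4^2$, and set
\[
W=(S_d+\eta/2)\,\frac{\phi^2}{\|\phi\|_4^2},\qquad\mathcal K_x(s)=-\frac{W_x\Gamma'(s)}{\sigma^2}.
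\]
The function $\mathcal K_x$ is odd, vanishes for $|s|\ge a$, and has slope $W_x$ at $0$.

\emph{Claim. There are $r,\delta,D_0$ such that no continuous nondecreasing path of functions $y$ on $\bar B_r$ leads from $y\equiv0$ to $y_0\ge D_0$ while satisfying $|\Delta y+\mathcal K(y-a-1)|\le4\delta$ on $B_r$.}

Since $\langle\phi,W\phi\rangle>\langle\phi,-\Delta\phi\rangle$, the top eigenvalue $m$ of $W^{1/2}G^\infty W^{1/2}$ exceeds $1$. So there is $\xi>0$, tending to $0$ at infinity, with $-\Delta\xi=W\xi/m$. For small $\kappa$ put $\underline z=\kappa\xi-\kappa^2$. This function is harmonic off $\operatorname{supp}W$. On $\operatorname{supp}W$ it satisfies $\underline z>0$ and $\Delta\underline z+\mathcal K(\underline z)>0$. The function $\bar z=-\underline z$ satisfies the opposite inequalities.

Suppose that a path exists. Let $b+a+1$ be the value at $0$ of the harmonic extension of the boundary values of $y$. Put $z=b+G^\infty\mathcal K(y-a-1)$, and let $C_*$ bound the second term. Take $D_0=2C_*+a+3$ and $\delta r^2$ small. Then $b$ increases continuously from $-a-1$ to $C_*+1$, and we stop the path there.

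The harmonic extension is nonnegative, so it oscillates by $O(1/r)$ on $\operatorname{supp}W$. Hence on $\operatorname{supp}W$ we have $z=y-a-1+o(1)$ and $\Delta z+\mathcal K(z)=o(1)$, as $r\to\infty$ and $\delta r^2\to0$. Elsewhere $z$ is harmonic, and it tends to $b$ at infinity.

Initially $z<\bar z$. While $b\le0$, a first contact with $\bar z$ would occur on $\operatorname{supp}W$, by the maximum principle. The strict inequality for $\bar z$ excludes this. In the same way, going backwards from the end of the path, $z>\underline z$ while $b\ge0$. At $b=0$ we obtain $0<\underline z<z<\bar z<0$ on $\operatorname{supp}W$, a contradiction.

\step{2}{A monotone evolution.} Set
\[
k_*=\|W\|_2/\sqrt\gamma,\qquad\mathfrak p=e^{-k_*^2/2-2k_*},\qquad N=\lceil\mathfrak p^{-2d}\rceil,\qquad F_0=\eps\mathfrak p .
\]
On $\Lambda$, starting from $u=0$, solve
\[
\dot u=\min\{1,e_+\},\qquad e:=-Lu+\eps f(u)+F_0 .
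\]
Since $\log N\le C\eps^{-2}$, there is a constant $C_0$, independent of $r$ and $\delta$, such that the event
\[
\mathcal G=\big\{|\eps f_x(s)|+|\eps f_x'(s)|\le C_0\text{ for all }x\in\Lambda,\ 0\le s\le N^3\big\}
\]
has probability at least $1-N^{-3}$.

On $\mathcal G$ we have $u\le(C_0+2)N^2$ and $\dot e\ge-Ce_+$. Consequently $e\ge-C_0$, and $e_x\ge0$ once the site $x$ has moved. If $e_x>\delta$ at some time, then $e_x\ge c\delta$ during the following unit of time. The limit $u^\infty$ satisfies $-C_0\le e\le0$.

The energy identity reads
\[
\mathrm{Diss}:=\int_0^\infty\sum_xe_x\dot u_x\,dt=-\tfrac12\langle u^\infty,Lu^\infty\rangle+\sum_x\Big(F_0u_x^\infty+\eps\int_0^{u^\infty_x}f_x\Big).
\]
The increments of $\int_0^sf_x$ have variance at most a constant times their length. So the Sudakov--Fernique inequality gives
\begin{equation}\label{up}
N^{-d}\,\E[1_{\mathcal G}\mathrm{Diss}]\le F_0\,\E[1_{\mathcal G}u_0^\infty]+CN .
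\end{equation}

\step{3}{Traps are met at rate $\mathfrak p$.} Fix a large constant $D\ge D_0$. Let $t_j$ be the time at which $u_0$ reaches $jD$, and let $n_j=\PP(t_j<\infty)$. Let $\Phi_j$ be the event that $\mathcal G$ holds and that $e_x>\delta$ for some $x\in B_{2r}$ at some time in $[t_j,t_{j+2})$.

On $\mathcal G\setminus\Phi_j$ we have $|\Delta u|\le C$ on $B_{2r}$ during this time interval. Apply Harnack's inequality to the nonnegative increments of $u$. If $D$ is large depending on $r$, then for $i=j,j+1$ with $t_{i+1}<\infty$,
\begin{equation}\label{har}
a+1\le u(t_{i+1})-u(t_i)\le C_1D\qquad\text{on }\bar B_r .
\end{equation}

The path is monotone. So on the event $\{t_i<\infty,\ \lceil u(t_i)\rceil=\mathbf n\}$, both this event and the path up to $t_i$ are determined by $(f_x(s):s\le\mathbf n_x)$. Call this information the past at $t_i$. The noise at heights $s\ge u_x(t_i)+a+1$ is independent of it.

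Given the past at $t_j$, with probability at least $3/4$ for small $\eps$, we have
\[
|\eps f_x(u_x(t_j)+s)|\le\delta\qquad\text{for }x\in B_r,\ a+1\le s\le2C_1D .
\]
Let $A_j$ be the event that $t_{j+1}<\infty$ and that $|\eps f_x(u_x(t_{j+1})+s)|\le\delta$ for $x\in B_r$ and $0\le s\le C_1D$. By \eqref{har},
\[
\PP(A_j)\ge n_{j+1}-\tfrac14n_j-\PP(\Phi_j)-N^{-3}.
\]

Now condition on the past at $t_{j+1}$ and define $\eps k_x(s)=\mathcal K_x(s-u_x(t_{j+1})-a-1)$. This is a Cameron--Martin direction of norm $k_*$ that vanishes on the past. Its Wiener integral
\[
\hat k=\sum_x\frac{W_x}{\eps\sigma^2}\,f_x'\big(u_x(t_{j+1})+a+1\big)
\]
is independent of the past, and it exceeds $2k_*$ with probability at most $1/4$. Let $T_j$ be the event that $f-k$ belongs to $A_j$. By the Cameron--Martin formula,
\[
\PP(T_j)=\E\big[1_{A_j}e^{-\hat k-k_*^2/2}\big]\ge\mathfrak p\big(\PP(A_j)-\tfrac14n_{j+1}\big).
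\]

Suppose that $T_j$ and $\mathcal G$ hold, that $\Phi_j$ does not, and that $t_{j+2}<\infty$. Then $0\le e\le\delta$ on $B_r$ between $t_{j+1}$ and $t_{j+2}$. By \eqref{har}, $y=u-u(t_{j+1})$ is a path of the kind excluded in Step 1. Hence
\[
\PP(\Phi_j)\ge\PP(T_j)-(n_{j+1}-n_{j+2})-N^{-3}.
\]
Combine the three inequalities and sum over $0\le j\le CN^2$. The differences $n_{j+1}-n_{j+2}$ telescope, and we obtain
\[
2\sum_j\PP(\Phi_j)\ge\frac{\mathfrak p}2\sum_jn_j-C\ge\frac{\mathfrak p}{2D}\,\E[1_{\mathcal G}u^\infty_0]-C .
\]

\step{4}{Conclusion.} On $\Phi_j$, an energy of at least $c\delta^2$ is dissipated in $B_{2r}$ during $[t_j,t_{j+2}+1]$. These intervals have bounded overlap, because $\dot u\le1$. By translation invariance, the left-hand side of \eqref{up} is therefore at least $c\sum_j\PP(\Phi_j)$. Since $F_0=o(\mathfrak p)$,
\[
\E[1_{\mathcal G}u_0^\infty]\le CN/\mathfrak p\le CN^{9/8}.
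\]
So with probability tending to one, $\mathcal G$ holds and $\avg_\Lambda u^\infty\le N^{5/4}$. On this event $\Delta u^\infty\ge-C$. The mean value inequality on cubes of radius $\rho=N^{1-1/(2d)}$ gives
\[
0\le u^\infty\le C\rho^2+C(N/\rho)^dN^{5/4}\le CN^{2-1/d}=:h .
\]
Thus $u^\infty$ is an $F$-supersolution on $B_R$, with $R=\lfloor N/3\rfloor$ and $F=F_0-hN^{-2}$. Finally $hN^{-2}\le C\mathfrak p^2=o(F_0)$, and $\|W\|_2=S_d+\eta/2$. This proves the lemma. \qed

\section{Appendix}

\textbf{(A1) Green functions} (see \cite{LL}). On $\Lambda$, uniformly in $N$,
\[
G^0_{xy}\asymp(1+|x-y|)^{2-d},\qquad|\nabla G^0_{xy}|\le C(1+|x-y|)^{1-d},\qquad G^0_{xy}\le G^\infty_{xy}+CN^{2-d}.
\]
The kernel $G^\infty$ is asymptotic to the Newton kernel. The Sobolev inequality gives $\lambda(0)\ge c_d$. The sharp constant in $\R^4$ satisfies $\bar S_4^2=32\pi^2/3$ \cite{Ta}.

\textbf{(A2) The ground state identity.} For all functions $h,\varphi,\varphi'$ on $\Lambda$, with the first sum running over edges,
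\[
\langle h\varphi,H(h\varphi')\rangle=\sum_{\{x,y\}}h_xh_y(\varphi_x-\varphi_y)(\varphi'_x-\varphi'_y)+\sum_xh_x(Hh)_x\varphi_x\varphi'_x .
\]
In particular, if $\sum_i\zeta_i^2=1$, then $\sum_i\EE(\zeta_i\phi)\le\EE(\phi)+C_d\max\big(\sum_i|\nabla\zeta_i|^2\big)\|\phi\|_2^2$.

\textbf{(A3) Log-concave perturbations of a Gaussian.} Let $\nu$ have a log-concave density with respect to the Gaussian measure of covariance $\gamma\,\mathrm{Id}$. Then $\nu$ is the image of that measure under a contraction \cite{Ca}. Hence \cite{Le}
\[
\mathrm{Ent}_\nu(\Phi^2)\le2\gamma\,\E|\nabla\Phi|^2,
\]
and a set at distance $D$ from a set of measure at least $1/2$ has measure at most $e^{-D^2/2\gamma}$.

\textbf{(A4) The bound $S_4\le7$.} Let $\phi$ equal $1$ at the origin of $\Z^4$, $1/8$ at its eight neighbors, and $0$ elsewhere. Then $\|\phi\|_4\ge1$ and $\langle\phi,-\Delta\phi\rangle=8(7/8)^2+56(1/8)^2=7$.

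\begin{thebibliography}{99}\small
\bibitem{AT} L. Ambrosio, D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, Anal. PDE 7 (2014).
\bibitem{Bl} G. Blatter, M. Feigel'man, V. Geshkenbein, A. Larkin, V. Vinokur, Vortices in high-temperature superconductors, Rev. Mod. Phys. 66 (1994).
\bibitem{BT} T. Bodineau, A. Teixeira, Interface motion in random media, Comm. Math. Phys. 334 (2015).
\bibitem{Ca} L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, Comm. Math. Phys. 214 (2000).
\bibitem{DDGHS} N. Dirr, P. Dondl, G. Grimmett, A. Holroyd, M. Scheutzow, Lipschitz percolation, Electron. Commun. Probab. 15 (2010).
\bibitem{DDS} N. Dirr, P. Dondl, M. Scheutzow, Pinning of interfaces in random media, Interfaces Free Bound. 13 (2011).
\bibitem{DJS} P. Dondl, M. Jesenko, M. Scheutzow, Pinning of interfaces in a random medium with zero mean, Interfaces Free Bound. 23 (2021).
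\bibitem{DS} P. Dondl, M. Scheutzow, Ballistic and sub-ballistic motion of interfaces in a field of random obstacles, Ann. Appl. Probab. 27 (2017).
\bibitem{DKPR} S. Duane, A. Kennedy, B. Pendleton, D. Roweth, Hybrid Monte Carlo, Phys. Lett. B 195 (1987).
\bibitem{FI} J. Fischer, J. Ingmanns, A sufficient criterion for ballistic behavior of forced geometric motions in random environment, arXiv:2611.32724.
\bibitem{Fi} D. S. Fisher, Interface fluctuations in disordered systems: $5-\epsilon$ expansion and failure of dimensional reduction, Phys. Rev. Lett. 56 (1986).
\bibitem{FLRT} Y. Fyodorov, P. Le Doussal, A. Rosso, C. Texier, Exponential number of equilibria and depinning threshold for a directed polymer in a random potential, Ann. Physics 397 (2018).
\bibitem{IO} R. Ignat, F. Otto, The magnetization ripple: a nonlocal stochastic PDE perspective, J. Math. Pures Appl. 130 (2019).
\bibitem{La} R. Labusch, Calculation of the critical field gradient in type-II superconductors, Cryst. Lattice Defects 1 (1969).
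\bibitem{LO} A. Larkin, Yu. Ovchinnikov, Pinning in type II superconductors, J. Low Temp. Phys. 34 (1979).
\bibitem{LL} G. Lawler, V. Limic, Random Walk: A Modern Introduction, Cambridge Univ. Press, 2010.
\bibitem{Le} M. Ledoux, The Concentration of Measure Phenomenon, Amer. Math. Soc., 2001.
\bibitem{LSS} T. Liggett, R. Schonmann, A. Stacey, Domination by product measures, Ann. Probab. 25 (1997).
\bibitem{Li} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, I, Rev. Mat. Iberoamericana 1 (1985).
\bibitem{NSTL} T. Nattermann, S. Stepanow, L.-H. Tang, H. Leschhorn, Dynamics of interface depinning in a disordered medium, J. Phys. II France 2 (1992).
\bibitem{PS} G. Parisi, N. Sourlas, Random magnetic fields, supersymmetry, and negative dimensions, Phys. Rev. Lett. 43 (1979).
\bibitem{Ta} G. Talenti, Best constant in Sobolev inequality, Ann. Mat. Pura Appl. 110 (1976).
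\end{thebibliography}

\end{document}
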